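\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sd}{\mathbb S^2}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title[The Gelfand problem in non-convex domains]{A priori estimates and compactness for the Gelfand problem in non-convex three-dimensional domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Gelfand problem in an arbitrary smooth bounded domain of $\R^3$. We prove that its classical solutions are uniformly bounded near the boundary, and in $H^1_0$, as long as the parameter stays away from zero. Nothing is assumed on the shape of the domain, nor on the mass, energy or Morse index of the solutions. The main tool is a three-dimensional counterpart of the $\sup+\inf$ inequality.
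\end{abstract}

\maketitle

\section{Introduction}

The model of thermal ignition studied by Gelfand \cite{Ge} leads to the problem
\begin{equation}\label{G}
-\Delta u=\lambda e^u\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\R^n$ is a smooth bounded domain and $\lambda>0$. For $n\ge3$ the nonlinearity is supercritical, and no a priori $L^\infty$ bound holds: in the unit ball of $\R^3$ there is an unbounded sequence of solutions with $\lambda\to2$, see \cite{JL}. One can still ask whether the solutions have bounded energy, and whether their blow-up is confined to the interior.

In convex domains the method of moving planes gives bounds near the boundary \cite{GNN,DLN}. In general domains it has to be combined with a Kelvin transform, which requires either $n=2$ or a growth condition that excludes $e^u$. The question of whether critical points stay away from the boundary of a non-convex domain when $n\ge3$ goes back to \cite{GNN}; see also \cite{CP}. As for the energy, the Pohozaev identity bounds it in star-shaped domains. The other general estimates that we know of restrict the solutions. Stable solutions are treated in \cite{CFRS}. Solutions of bounded Morse index are treated in \cite{FZ} for convex domains, and in \cite{Le} for star-shaped domains or under integral bounds. The blow-up theory of \cite{DL,DH,FWWW} applies to sequences whose energy is known to be bounded.

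In this paper we obtain both estimates for all solutions, in every smooth bounded domain of $\R^3$, when $\lambda\ge\lambda_0>0$.

The difficulty comes from the solutions of
\begin{equation}\label{eq}
-\Delta u=e^u
\end{equation}
that concentrate along curves, like the planar bubble
\begin{equation}\label{bubble}
u(x)=\log\frac{8\delta^2}{(\delta^2+x_1^2+x_2^2)^2}.
\end{equation}
Such a filament has bounded mass per unit length, but its energy per unit length is large and acts as a tension. A tense filament can wrap around a concave part of $\partial\Omega$, and this does happen as $\lambda\to0$, see \cite{WYZ}. To exclude it we show that a lower bound $u\ge-L$ limits the local energy to a power of $L$. In the plane, this role is played by the $\sup+\inf$ inequality of \cite{Sh,BLS}. That a lower bound controls the local \emph{mass} is a known principle, used for curvature equations in \cite{CL,DLR}; Lemma~\ref{basic}(c) is a version of it. The energy requires a different argument.

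We slice by concentric spheres. Since forces are balanced, a tense filament crosses each sphere in at least two regions. Each region then carries almost $4\pi$ of mass by Moser's inequality, a mechanism reminiscent of \cite{Au}. The total $8\pi$ is exactly the borderline value, being the mass on spheres of the singular solution $\log(2/|x|^2)$. For this reason we need the lower bound with an additive error, which the monotonicity formula allows us to sum over all scales. This leads to a differential inequality, which we integrate from the smallest scale carrying a large energy.

Section~\ref{s2} contains the notation, the statements and some known facts. Local energy estimates are collected in Section~\ref{s3}. The mass on spheres is estimated in Section~\ref{s4}, and the differential inequality is studied in Section~\ref{s5}. Section~\ref{s6} concludes the proofs.

\section{Notation, main results and preliminaries}\label{s2}

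From now on $n=3$ and all solutions are classical, hence smooth. We write $B_r=B_r(0)$ and $d(x)=\operatorname{dist}(x,\partial\Omega)$. The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Main results}

\begin{theorem}\label{main}
Let $\Omega\subset\R^3$ be a smooth bounded domain and let $\lambda_0>0$. There exist $\delta,C>0$, depending only on $\Omega$ and $\lambda_0$, such that every solution of \eqref{G} with $\lambda\ge\lambda_0$ satisfies
\[
\int_\Omega\big(|\nabla u|^2+ue^u\big)\le C,\qquad \|u\|_{C^2(\{d<\delta\})}\le C,\qquad \inf_{\{d<\delta\}}|\nabla u|\ge\frac1C .
\]
\end{theorem}

\begin{theorem}\label{compact}
Let $(\lambda_j,u_j)$ solve \eqref{G}, with $\lambda_j\ge\lambda_0>0$. Along a subsequence, $\lambda_j\to\lambda$, $u_j\rightharpoonup u$ in $H^1_0(\Omega)$ and $e^{u_j}\to e^u$ in $L^1(\Omega)$, so that $u$ is a weak solution of \eqref{G}. Moreover, $u_j\to u$ locally smoothly in $\overline\Omega\setminus\Sigma$, where $\Sigma\subset\Omega$ is compact and $\mathcal H^1(\Sigma)=0$.
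\end{theorem}

Both rest on the following local result.

\begin{theorem}\label{local}
There exist universal constants $C,p$ with the following property. If $u$ solves \eqref{eq} in $B_4\subset\R^3$ and $u\ge-L$, where $L\ge1$, then
\[
\int_{B_1}|\nabla u|^2\le CL^p,\qquad \int_{B_1}u^+e^u\le CL^p\int_{B_2}e^u .
\]
\end{theorem}

\begin{remark}
The solutions of \cite{WYZ} on solid tori show that Theorem~\ref{main} fails for $\lambda_0=0$. Those of \cite{JL} show that $\Sigma$ may be nonempty, and that $\sup_{B_1}u$ cannot be bounded in Theorem~\ref{local}. By \eqref{bubble}, the energy bound must grow at least linearly in $L$. We do not determine the best $p$, and our proof does not cover $n\ge4$.
\end{remark}

\subsection{Preliminaries}

For a solution of \eqref{eq} we set $\mu=e^u\,dx$ and
\begin{gather*}
\Theta(x,r)=\frac{\mu(B_r(x))}r,\qquad E(x,r)=\frac1r\int_{B_r(x)}|\nabla u|^2,\qquad \sigma(x,r)=\frac1{r^2}\int_{B_r(x)}|\nabla u|,\\
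w(x,r)=\fint_{\partial B_r(x)}u+2\log r,\qquad \ell(x,r)=1+\Big(-\inf_{B_r(x)}u-2\log r\Big)^+,\\
I(x,r)=\frac1r\iint_{B_r(x)\times B_r(x)}\frac{d\mu(y)\,d\mu(z)}{|y-z|},\qquad \E=\frac12E-\Theta+8\pi w .
\end{gather*}
These quantities are compatible with the scaling $u(x+r\,\cdot)+2\log r$, which preserves \eqref{eq}. Notice that
\begin{equation}\label{ell}
\ell(y,\rho)\le\ell(x,r)+2\log(r/\rho)\qquad\text{if }B_\rho(y)\subset B_r(x).
\end{equation}
The stress tensor $S=(\frac12|\nabla u|^2-e^u)\,\mathrm{Id}-\nabla u\otimes\nabla u$ is divergence free.

Once a centre $x$ is fixed, we put $U(t,\theta)=u(x+e^t\theta)+2t$ for $\theta\in\Sd$, and we abbreviate $w(t)=w(x,e^t)$, $\E(t)=\E(x,e^t)$. When applied to functions of $(t,\theta)$, the symbols $\nabla$ and $\Delta$ act on $\theta$ only. Then
\begin{equation}\label{cyl}
U_{tt}+U_t+\Delta U+e^U=2 .
\end{equation}
We define
\[
m(t)=\int_{\Sd}e^U,\qquad k(t)=\int_{\Sd}U_t^2,\qquad g(t)=\int_{\Sd}|\nabla U|^2,
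\]
so that $\Theta(x,e^t)=\int_{-\infty}^te^{s-t}m(s)\,ds$. Part (b) below is the known monotonicity formula, see for instance \cite{DH}.

\begin{lemma}\label{basic}
\begin{enumerate}
\item[(a)] $w<2$ and $w'(t)=2-\Theta(x,e^t)/4\pi$.
\item[(b)] $\E=\frac12g-\frac12k-m+8\pi w+8\pi$ and $\E'=k$.
\item[(c)] $(\Theta+\sigma+|w|)(x,\vartheta r)\le C_\vartheta\,\ell(x,r)$ for $0<\vartheta<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formula for $w'$ is the divergence theorem. Let $\bar u$ be the spherical mean of $u$. By Jensen's inequality, $\phi=\bar u-\bar u(r)\ge0$ satisfies $-\Delta\phi\ge e^{\bar u(r)+1}\phi$ in $B_r(x)$. Hence $e^{w+1}\le\pi^2$, which gives (a).

Integrating $\operatorname{div}(S(y)(y-x))$ over the ball gives
\[
\tfrac12E-3\Theta=\tfrac12g-\tfrac12\int_{\Sd}(U_t-2)^2-m .
\]
By (a), the last integral equals $k+4\Theta-16\pi$. This is the first identity in (b). The second follows by multiplying \eqref{cyl} by $U_t$.

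For (c) let $r=1$. Then $-\ell(x,1)+2\log s\le w(x,s)<2$ for $s<1$. By (a), this bounds the mass of every smaller ball by a multiple of $\ell(x,1)$. It also bounds $\|u\|_{L^1(B_1(x))}$, and interior estimates then bound $\sigma$.
\end{proof}

By the \emph{Newtonian decomposition} on $B_R(x)$ we mean $u=v+h$, where
\[
v(y)=\frac1{4\pi}\int_{B_R(x)}\frac{d\mu(z)}{|y-z|}\ge0,\qquad \|\nabla v\|_{L^2(\R^3)}^2=\frac R{4\pi}I(x,R).
\]
The function $h$ is harmonic, and $e^h\le e^u$ is subharmonic. Therefore
\begin{equation}\label{h}
R|\nabla h|\le C(\sigma+\Theta)(x,R),\qquad R^2e^h\le C\Theta(x,R)\qquad\text{in }B_{3R/4}(x).
\end{equation}
Consequently, if $B_r(y)\subset B_{3R/4}(x)$,
\begin{equation}\label{sig}
(\sigma+\Theta)(y,r)\le C\frac rR(\sigma+\Theta)(x,R)+C\int_{B_R(x)}\frac{r\,d\mu(z)}{(r+|y-z|)^2}.
\end{equation}

Finally, we recall two results. The first is the small-energy theorem of \cite{DL,DH}, in the form given in \cite[Theorem 1.1]{FWWW}: there are $\eps_*,C>0$ such that
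\begin{equation}\label{epsreg}
E(x,r)+\Theta(x,r)\le\eps_*\quad\Longrightarrow\quad e^{u(x)}\le Cr^{-2}.
\end{equation}
The second follows from Moser's inequality \cite{Mo} on a disc by stereographic projection: if $\phi\in H^1(\Sd)$ vanishes on a cap of radius $1$, then
\begin{equation}\label{moser}
\log\int_{\Sd}e^{2\phi}\le\frac1{4\pi}\int_{\Sd}|\nabla\phi|^2+C .
\end{equation}

\section{Local energy estimates}\label{s3}

The third estimate below adapts the argument of Da Lio \cite{DL}, who applies the Pohozaev identity on a well chosen sphere. We combine it with Hedberg's pointwise estimate \cite{He}.

\begin{lemma}\label{self}
\begin{enumerate}
\item[(a)] $\Theta(x,r)^2\le2I(x,r)\le CE(x,2r)$.
\item[(b)] $E(x,r)\le CI(x,2r)+C\sigma(x,2r)^2$.
\item[(c)] $I(x,r)\le C\Theta(x,4r)\,(1+E(x,8r))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x=0$ and $r=1$. Let $v_1$ be the potential of $\mu|_{B_1}$, and let $\eta$ be a cut-off between $B_1$ and $B_2$. If $-\Delta f=e^u$ in $B_2$, then by the Sobolev inequality
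\[
\|\nabla v_1\|_2^2\le\int\eta v_1\,d\mu=\int\nabla f\cdot\nabla(\eta v_1)\le C\|\nabla f\|_{L^2(B_2)}\|\nabla v_1\|_2 .
\]
Thus
\begin{equation}\label{If}
I(0,1)\le C\int_{B_2}|\nabla f|^2 .
\end{equation}
The choice $f=u$ gives the second inequality in (a), and the first is obvious. Part (b) follows from the Newtonian decomposition on $B_2$.

For (c), write $u=v+h$ on $B_4$. Put $\mu'=\mu|_{B_4}$, $m_0=\mu(B_4)$ and $E_0=1+E(0,8)$. By (a) and \eqref{h}, we have $m_0\le CE_0$, and in $B_3$
\[
|\nabla h|\le CE_0,\qquad \log^+(e^u/m_0)\le v+C .
\]
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. The $L\log L$ maximal inequality \cite[Chapter I]{St} gives
\[
\int_{B_{5/2}}\mathcal M\mu'\le Cm_0+C\int_{B_3}v\,d\mu\le CE_0 .
\]
By Fubini's theorem and the weak $(1,1)$ inequality in one variable, there is $\rho\in(2,\frac52)$ such that
\[
\int_{\partial B_\rho}\mathcal M\mu'\le CE_0,\qquad \mu'\big(\{||y|-\rho|<s\}\big)\le Cm_0s\quad\text{for all }s>0 .
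\]
For $y\in\partial B_\rho$ we then have $\mu'(B_s(y))\le C\min\{m_0s,\,s^3\mathcal M\mu'(y)\}$, whence
\[
|\nabla v(y)|\le C\int_0^\infty\frac{\mu'(B_s(y))}{s^3}\,ds\le C\sqrt{m_0\,\mathcal M\mu'(y)} .
\]
Now multiply $-\Delta v=e^u$ by $y\cdot\nabla v=y\cdot\nabla u-y\cdot\nabla h$ and integrate over $B_\rho$. Dropping the boundary terms with a favourable sign,
\[
\frac12\int_{B_\rho}|\nabla v|^2\le\frac\rho2\int_{\partial B_\rho}|\nabla v|^2+\int_{B_\rho}(3+y\cdot\nabla h)\,d\mu\le Cm_0E_0 .
\]
We conclude by \eqref{If} with $f=v$.
\end{proof}

Next we replace the smallness of the energy in \eqref{epsreg} by a bound on $\sigma$. Compare \cite[Section 6]{FWWW}, where that hypothesis is also relaxed.

\begin{lemma}\label{small}
For every $\Lambda\ge1$ there exist $\eps,C_\Lambda>0$ such that, if $\sigma(0,1)\le\Lambda$ and $\Theta(0,1)\le\eps$, then $e^u+|\nabla u|\le C_\Lambda$ in $B_{1/4}$.
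\end{lemma}

\begin{proof}
Choose $\rho\in(\frac12,\frac34)$ such that $\mu(B_1\cap\{||y|-\rho|<s\})\le C\eps s$ for all $s>0$. For $x\in B_\rho$ put $r_x=\rho-|x|$. Then $\mu(B_1\cap B_s(x))\le C\eps s$ for $s\ge r_x/100$, and \eqref{sig} gives $\sigma(x,r_x/50)\le C\Lambda$.

The number $A=\sup_{x\in B_\rho}E(x,r_x/100)$ is finite, because $u$ is smooth. By covering, $E(x,4r_x/25)\le CA$. Lemma~\ref{self} yields
\[
I(x,r_x/50)\le C\eps(1+A),\qquad A\le C\eps(1+A)+C\Lambda^2 .
\]
Hence $A\le C\Lambda^2$ if $\eps$ is small. For $x\in B_{1/3}$ and $r\le10^{-3}$, the Newtonian decomposition on $B_{r_x/50}(x)$ now gives
\[
E(x,r)+\Theta(x,r)\le C\Lambda^2(\eps/r+r^2).
\]
Choosing first $r$ and then $\eps$, we can apply \eqref{epsreg}. Thus $e^u$ is bounded in $B_{1/3}$, and the gradient bound follows.
\end{proof}

The last lemma bounds the energy at one scale in terms of $\E$ at a smaller one.

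\begin{lemma}\label{up}
Let $\rho\le r/100$, $a=\inf_{B_{2r}(x)}u$, and
\[
Q=\frac1r\int_{B_{3r/2}(x)}\Big(\ell(x,2r)+\log\frac r\rho+\E^+(y,\rho)\Big)\,d\mu(y).
\]
Then
\[
\frac1r\int_{B_r(x)}(u-a)\,d\mu\le CQ,\qquad E(x,r/2)\le CQ+C\sigma(x,r)^2 .
\]
\end{lemma}

\begin{proof}
Put $l=\ell(x,2r)+\log(r/\rho)$ and $s=\rho/40$. Cover $B_r(x)$ by balls $B_s(y_i)$, centred in it, such that the balls $B_{8s}(y_i)$ have bounded overlap. Write $u=v_i+h_i$ on $B_{2s}(y_i)$. By \eqref{h}, \eqref{ell} and Lemma~\ref{basic}(c), we have $h_i-a\le Cl$ in $B_s(y_i)$. Lemma~\ref{self}(c) then gives
\[
\int_{B_s(y_i)}(u-a)\,d\mu\le C\mu(B_{8s}(y_i))\big(l+E(y_i,16s)\big).
\]
For $y\in B_{8s}(y_i)$ we have $E(y_i,16s)\le CE(y,\rho)\le C(\E^+(y,\rho)+l)$, again by Lemma~\ref{basic}(c). Summing over $i$ proves the first estimate.

The function $u-a$ dominates the Green potential of $\mu$ in $B_{2r}(x)$. Hence $rI(x,r)\le C\int_{B_r(x)}(u-a)\,d\mu$, and the second estimate follows from Lemma~\ref{self}(b).
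\end{proof}

\section{A lower bound for the mass on spheres}\label{s4}

Let $\beta=\mathbf 1_{[0,1]}*\mathbf 1_{[0,1]}*\mathbf 1_{[0,1]}$. This is a probability density on $[0,3]$. We define
\[
M(t)=\int\beta(s)\,m(t+s)\,ds .
\]
This section is devoted to the following estimate.

\begin{proposition}\label{sphere}
For every $\Lambda$ there exist $c,C>0$ with the following property. Assume that $(\sigma+\Theta)(x,e^{t+8})\le\Lambda$ and $\E(t-1)\ge1$. Put $N=2-w(t)$ and $\kappa=\E(t+4)-\E(t-1)$. Then
\begin{equation}\label{star}
M(t)\ge8\pi+\frac{cN-C(1+\kappa)}{\E(t+4)+N}.
\end{equation}
\end{proposition}

By scaling we take $t=0$. In this section the constants depend on $\Lambda$. We write $w_0=w(0)$ and $\T=\E(4)+N$, and we note that $\kappa=\int_{-1}^4k\,dt$. The Newtonian decomposition on $B_{e^8}(x)$ gives
\begin{equation}\label{osc}
\int_{-1}^4m\,dt+\sup_{[-1,4]}|w-w_0|+\int_{-1}^4\!\int_{\Sd}(U-w_0)^2\le C .
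\end{equation}
Let $\eta>0$ be a small constant, to be fixed along the proof. If $1+\kappa>\eta\T$, then \eqref{star} holds trivially for $C$ large. So we assume
\begin{equation}\label{pinch}
1+\kappa\le\eta\T .
\end{equation}
We shall use the weak form of \eqref{cyl},
\begin{equation}\label{weak}
\iint\varphi e^U=\iint\big(\varphi_tU_t+\nabla\varphi\cdot\nabla U-\varphi(U_t-2)\big).
\end{equation}
Given a cut-off $\zeta:\Sd\to[0,1]$, we set $V=\zeta(U-w_0)$ and
\begin{gather*}
g_\zeta(t)=\int_{\Sd}|\nabla V|^2,\qquad m_\zeta(t)=\int_{\Sd}\zeta e^U,\\
H(t)=\int_{\Sd}V\zeta e^U,\qquad b(t)=\int_{\Sd}\zeta(1-\zeta)(U-w_0)^+e^U .
\end{gather*}

We first find two regions, each of which carries a large and almost constant energy.

\begin{lemma}\label{two}
There exist smooth cut-offs $\zeta_\pm$, with $\zeta_++\zeta_-\le1$ and $|\nabla\zeta_\pm|\le C$, each vanishing on a cap of radius $1$, that have the following property. For $\zeta=\zeta_\pm$ there is a number $T_\zeta\in[\T/30,\,C\T]$ such that
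\begin{equation}\label{const}
\int_0^3\big(|g_\zeta-T_\zeta|+b\big)\,dt\le C(1+\kappa).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. Balance of forces.} By Lemma~\ref{basic}(b) and \eqref{osc},
\[
T:=\int\beta g\,dt=2\E(4)+16\pi N+O(1+\kappa),
\]
so that $\T\le T\le C\T$. The flux of $S$ through each sphere vanishes, that is,
\[
\int_{\Sd}\Big[\Big(\tfrac12|\nabla U|^2-\tfrac12(U_t-2)^2-e^U\Big)\theta-(U_t-2)\nabla U\Big]=0 .
\]
Consider the probability measure $\varpi=T^{-1}\big(\int\beta|\nabla U|^2dt\big)\,d\theta$. By the last identity and \eqref{pinch}, $|\int\theta\,d\varpi|\le C\sqrt\eta$. One of the three coordinates of $\theta$, which we call $\xi$, satisfies $\int|\xi|\,d\varpi\ge\int\xi^2d\varpi\ge\frac13$. For small $\eta$ we get $\int\xi^\pm d\varpi\ge\frac17$, and hence
\begin{equation}\label{both}
\varpi(\{\xi>\tfrac1{10}\})\ge\tfrac1{25},\qquad\varpi(\{\xi<-\tfrac1{10}\})\ge\tfrac1{25}.
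\end{equation}

\emph{Step 2. A regular circle.} Apply the weak $(1,1)$ maximal inequality to the image of $e^U dt\,d\theta$ in the $(t,\xi)$-plane. We find $t_0\in[0,3]$ and $|a|\le\frac1{20}$ such that $\mu(B_s(y))\le Cs^2$ for all $s\le1$ and all $y$ on the circle $\{t=t_0,\ \xi=a\}$. By \eqref{sig}, $(\sigma+\Theta)(y,r)\le Cr|\log r|$ for small $r$. Lemma~\ref{small} therefore bounds $e^u$ and $|\nabla u|$ in a fixed neighbourhood of this circle. In view of \eqref{osc}, there is a constant $\delta\in(0,\frac1{100})$ such that
\begin{equation}\label{circle}
|U-w_0|+|U_t|+|\nabla U|+e^U\le C\qquad\text{on }\{t=t_0,\ |\xi-a|\le4\delta\}.
\end{equation}

\emph{Step 3. The band around it has little energy.} For a cut-off $\zeta$ let
\[
F_\zeta(t)=\int_{\Sd}\zeta^2\Big(\tfrac12|\nabla U|^2-\tfrac12U_t^2-e^U+2(U-w_0)\Big).
\]
Multiplying \eqref{cyl} by $\zeta^2U_t$ gives
\begin{equation}\label{F}
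F_\zeta'=\int_{\Sd}\zeta^2U_t^2-2\int_{\Sd}\zeta U_t\,\nabla U\cdot\nabla\zeta .
\end{equation}
Take $\zeta_0$ supported in $\{|\xi-a|<4\delta\}$ and equal to $1$ on $\{|\xi-a|\le3\delta\}$. Put $Y=\int_{-1}^4\int_{\Sd}\zeta_0^2|\nabla U|^2$. By \eqref{circle} and \eqref{F}, $|F_{\zeta_0}|\le C+\kappa+C\sqrt{\kappa Y}$ on $[-1,4]$. Integrating in $t$ and using \eqref{osc}, we obtain $Y\le C(1+\kappa)$.

Now use \eqref{weak} with $\varphi=\psi^2(U-w_0)^+$, where $\psi$ is supported in $(-1,4)\times\{|\xi-a|<3\delta\}$ and equals $1$ on $[0,3]\times\{|\xi-a|\le\delta\}$. This gives
\begin{equation}\label{band}
\int_0^3\!\int_{\{|\xi-a|\le\delta\}}(U-w_0)^+e^U\le C(1+\kappa).
\end{equation}

\emph{Step 4. Conclusion.} Let $\zeta_\pm$ be equal to $0$ where $\pm(\xi-a)\le0$, and to $1$ where $\pm(\xi-a)\ge\delta$. Let $\zeta$ be either of them and put $T_\zeta=2F_\zeta(0)$. The gradient of $\zeta$ is supported where $\zeta_0=1$. Hence \eqref{F} gives $|2F_\zeta-T_\zeta|\le C(1+\kappa)$ on $[0,3]$. Moreover, $\int_0^3|g_\zeta-2F_\zeta|\,dt\le C(1+\kappa+Y)$ by \eqref{osc}. Together with \eqref{band}, this proves \eqref{const}. In particular $T_\zeta=\int\beta g_\zeta\,dt+O(1+\kappa)$, and the bounds on $T_\zeta$ follow from \eqref{both} and \eqref{pinch}.
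\end{proof}

Applying \eqref{moser} on each sphere would produce the product $m_\zeta\,(g_\zeta-T_\zeta)$, which we cannot integrate. We apply it instead to averages in $t$, taken with respect to the densities
\[
\beta_{j,i}(t)=2^j\beta(2^jt-i),\qquad j\ge0 .
\]
They satisfy the refinement identity
\begin{equation}\label{refine}
\beta_{j,i}=\tfrac18\big(\beta_{j+1,2i}+3\beta_{j+1,2i+1}+3\beta_{j+1,2i+2}+\beta_{j+1,2i+3}\big).
\end{equation}
Since $\beta$ is comparable to $\operatorname{dist}(t,\{0,3\})^2$ on $[0,3]$ and $(\beta')^2\le C\beta$, the Hardy and Poincar\'e inequalities give, for every $\chi=\beta_{j,i}$,
\begin{equation}\label{hardy}
\int_{\{\chi>0\}}\Big(\chi+\frac{(\chi')^2}\chi\Big)f^2\le C\int\chi\,(f')^2\qquad\text{whenever }\int\chi f=0 .
\end{equation}
By scaling, the constant is independent of $j$ and $i$.

\begin{lemma}\label{bump}
Let $\zeta=\zeta_\pm$, and let $\chi=\beta_{j,i}$ be supported in $[0,3]$. Write $\langle f\rangle=\int\chi f\,dt$, $M_\chi=\langle m_\zeta\rangle$ and $\gamma_\chi=\big\langle\int_{\Sd}|\nabla(V-\langle V\rangle)|^2\big\rangle$. Then
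\[
\langle H\rangle\le M_\chi\Big(\frac{\langle g_\zeta\rangle}{4\pi}+w_0+C\Big)+\Big(2-\frac{M_\chi}{4\pi}\Big)\gamma_\chi+C\langle k\rangle+\langle b\rangle+1 .
\]
\end{lemma}

\begin{proof}
Let $Z=U-\langle U\rangle$, so that $\zeta Z=V-\langle V\rangle$. Let $d\nu=\chi\zeta e^Udt\,d\theta$, a measure of total mass $M_\chi$. We use \eqref{weak} with $\varphi=\chi\zeta^2Z$. Since $\langle Z\rangle=0$, we have $\iint\varphi=0$ and
\[
\iint\nabla\varphi\cdot\nabla U=\iint\chi\,\nabla(\zeta^2Z)\cdot\nabla Z=\gamma_\chi-\iint\chi Z^2|\nabla\zeta|^2\le\gamma_\chi .
\]
The remaining terms add up to $\iint\zeta^2U_t(\chi U_t+\chi'Z-\chi Z)$, which is at most $C\langle k\rangle$ by \eqref{hardy}. Hence
\begin{equation}\label{inner}
\int(V-\langle V\rangle)\,d\nu\le\gamma_\chi+C\langle k\rangle .
\end{equation}
On the other hand, $\int_{\Sd}|\nabla\langle V\rangle|^2=\langle g_\zeta\rangle-\gamma_\chi$. Jensen's inequality and \eqref{moser} give
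\[
\int\big(2\langle V\rangle-U\big)\,d\nu\le M_\chi\log\Big(\frac1{M_\chi}\int_{\Sd}\zeta e^{2\langle V\rangle}\Big)\le M_\chi\Big(\frac{\langle g_\zeta\rangle-\gamma_\chi}{4\pi}+C\Big)+1 .
\]
Finally,
\[
V=(2\langle V\rangle-U)+2(V-\langle V\rangle)+w_0+(1-\zeta)(U-w_0).
\]
We integrate this identity against $\nu$ and use the last two estimates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sphere}]
Since $M(0)\ge\int\beta(m_{\zeta_+}+m_{\zeta_-})\,dt$, it suffices to show that, for $\zeta=\zeta_\pm$,
\begin{equation}\label{half}
M_\beta:=\int\beta m_\zeta\,dt\ge4\pi+\frac{cN-C(1+\kappa)}\T .
\end{equation}
This is clear if $M_\beta\ge8\pi$, because $N\le\T$. So let $M_\beta<8\pi$.

Starting from $\beta$, we split by \eqref{refine} every density $\chi$ with $M_\chi<8\pi$, and we keep the others. After $q$ rounds, $\beta$ is a convex combination of densities $\chi$ with $M_\chi\le64\pi$. Each of them either satisfies $M_\chi\ge8\pi$ or has a support of length $3\cdot2^{-q}$. In the first case the term containing $\gamma_\chi$ in Lemma~\ref{bump} is nonpositive. In the second case $\gamma_\chi\to0$ uniformly as $q\to\infty$, because $U$ is smooth. In both cases,
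\[
\langle H\rangle\le M_\chi\Big(\frac{T_\zeta}{4\pi}+w_0\Big)+C\big\langle1+k+b+|g_\zeta-T_\zeta|\big\rangle+o(1).
\]
Apart from $o(1)$, this inequality is affine in $\chi$. We take the convex combination, let $q\to\infty$ and use \eqref{const}:
\[
\int\beta H\,dt\le M_\beta\Big(\frac{T_\zeta}{4\pi}-N\Big)+C(1+\kappa).
\]
Conversely, \eqref{weak} with $\varphi=\beta\zeta^2(U-w_0)$, together with \eqref{osc} and \eqref{const}, gives
\[
\int\beta H\,dt\ge\int\beta g_\zeta\,dt-C(1+\kappa)\ge T_\zeta-C(1+\kappa).
\]
Therefore
\[
(M_\beta-4\pi)\,T_\zeta\ge4\pi M_\beta N-C(1+\kappa).
\]
For small $\eta$ this first yields $M_\beta\ge2\pi$, and then \eqref{half}, since $T_\zeta$ is comparable to $\T$.
\end{proof}

\section{The smallest scale of large energy}\label{s5}

Here we prove that a lower bound on $u$ prevents $\E$ from being large at very small scales.

\begin{proposition}\label{scale}
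There exist universal constants $K,C,p\ge1$ with the following property. If $u\ge-L$ solves \eqref{eq} in $B_4$, where $L\ge1$, then $\E(y,\rho)<K$ for all $y\in B_{3/2}$ and $\rho\le\exp(-CL^p)$.
\end{proposition}

Proposition~\ref{sphere} is available only where the mass is bounded. The next lemma introduces a function which also increases at the remaining scales.

\begin{lemma}\label{lyap}
Let $u\ge-L$ in $B_1(x)$, where $L\ge1$. There is a locally Lipschitz function $\Phi:(-\infty,-10]\to[1,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] $\Phi(-10)\le CL$, and $\ell(x,e^{t+7})\le C\Phi(t)$ for all $t$.
\item[(b)] Suppose that $\E(t_0-1)\ge K\ge1$, and put
\[
\Psi(t)=\Phi(t)+C_1\int_{t-1}^{t+4}\log\frac{\E(s)}K\,ds\ge\Phi(t),\qquad t_0\le t\le-10 .
\]
For almost every such $t$, either $\Psi'(t)\ge1$, or
\begin{equation}\label{good}
(\sigma+\Theta)(x,e^{t+8})\le C\qquad\text{and}\qquad\Psi'(t)\ge\frac{c\,\Phi(t)-C}{\E(t+4)+\Phi(t)} .
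\end{equation}
In particular, $\Psi'\ge-C/K$.
\end{enumerate}
The constants $c,C,C_1$ are universal.
\end{lemma}

\begin{proof}
Let $\bar w(t)=\int\beta(s)w(t+s)\,ds$ and
\[
\Sigma_-(t)=\int_{-\infty}^te^{s-t}M(s)\,ds,\qquad\Sigma_+(t)=Le^t+\int_t^{-10}e^{t-s}M(s)\,ds .
\]
Then $\Sigma_-'=M-\Sigma_-$, $\Sigma_+'=\Sigma_+-M$ and $\bar w'=2-\Sigma_-/4\pi$. We define
\[
\Phi=6-\bar w+\frac{\Sigma_-}{4\pi}-\frac{(\Sigma_--24\pi)^+}{8\pi}+\frac{(\Sigma_+-24\pi)^+}{8\pi}.
\]
Observe that
\begin{equation}\label{Philow}
\Phi\ge1+(2-\bar w)+\frac{\Sigma_-+\Sigma_+}{8\pi}.
\end{equation}
Lemma~\ref{basic}(c) gives $\Phi(-10)\le CL$. Combined with \eqref{sig} for $R=\frac12$, it also gives
\begin{equation}\label{sigSig}
(\sigma+\Theta)(x,e^{t+8})\le CLe^t+C\int_{-\infty}^{-9}e^{-|s-t|}m(s)\,ds\le C(\Sigma_-+\Sigma_+)(t).
\end{equation}
By the Newtonian decomposition on $B_{e^{t+8}}(x)$, it follows that
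\[
u\ge h\ge\bar w(t)-2t-C(1+\Sigma_-+\Sigma_+)\qquad\text{in }B_{e^{t+7}}(x).
\]
With \eqref{Philow}, this proves (a).

Almost everywhere we have
\[
\Phi'=\frac M{4\pi}-2+\frac1{8\pi}\sum_\pm(\Sigma_\pm-M)\,\mathbf 1_{\{\Sigma_\pm>24\pi\}} .
\]
If $\Sigma_+$ or $\Sigma_-$ exceeds $24\pi$, then $\Psi'\ge\Phi'\ge1$. Otherwise $\Phi'=M/4\pi-2$, and \eqref{sigSig} allows us to apply Proposition~\ref{sphere} with a universal $\Lambda$. In this case $|\Phi-N|\le C$, so that
\[
\Phi'\ge\frac{c\,\Phi-C}{\E(t+4)+\Phi}-\frac{C\kappa}{\E(t+4)} .
\]
Since $\kappa/\E(t+4)\le\log\big(\E(t+4)/\E(t-1)\big)$, we obtain \eqref{good} for $C_1$ large.
\end{proof}

The inequality \eqref{good} produces growth only if $\Phi$ is large initially. This is provided by the following lemma. As in the two-dimensional argument of Brezis and Merle \cite{BM}, the point is that the inverse square of the distance to the concentration set is not integrable.

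\begin{lemma}\label{start}
For every $L\ge1$ there exists $K_0(L)$ with the following property. If $u\ge-L$ in $B_4$, $\E(0,1)\ge K$, and $\E(y,e^{-1})\le K$ for all $y\in B_3$, then $K<K_0(L)$.
\end{lemma}

\begin{proof}
The constants in this proof depend only on $L$. Let $J$ be a large integer, put $\rho=e^{-J}$, and suppose that $K$ is large in terms of $L$ and $J$. Lemma~\ref{up} with $r=2$ gives
\[
2K-32\pi\le E(0,1)\le CJ+C\int_{B_3}\E^+(y,\rho)\,d\mu(y).
\]
We know that $\E(y,\rho)\le K$ and $\mu(B_{7/2})\le C$. Hence there is a constant $\vartheta>0$ such that the set
\[
A=\{y\in B_3:\ \E(y,\rho)\ge\vartheta K\}
\]
satisfies $\mu(A)\ge c$. We may assume that $\vartheta K\ge J$.

Apply Lemma~\ref{lyap} at $y\in A$, with $t_0=1-J$ and with $\vartheta K$ in place of $K$. Since $\E(y,e^{-6})\le K$, we have $\Psi(-10)\le C$. Since $\Psi'\ge-C/J$, it follows that $\Phi\le C$ on $[1-J,-10]$. Thus $\ell(y,e^{7-j})\le C$ for every integer $j\in[10,J-1]$.

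Put $s=e^{-j}$. Then $u\ge2j-C$ in $B_s(y)$ and $\mu(B_{5s}(y))\le Cs$. By Lemma~\ref{basic}(a), the mean of $u$ over $B_s(y)$ is at most $2j+C$. So, for a suitable constant $C_2$, the set
\[
D_j=\{z\in B_{7/2}:\ |u(z)-2j|\le C_2\}
\]
contains half of $B_s(y)$ in measure. Consequently
\[
\mu(D_j\cap B_s(y))\ge cs\ge c\,\mu(B_{5s}(y))\qquad\text{for all }y\in A .
\]
Vitali's covering lemma gives $\mu(D_j)\ge c\,\mu(A)\ge c$. Each point belongs to at most $C_2+1$ of the sets $D_j$. Hence $c\,(J-10)\le(C_2+1)\,\mu(B_{7/2})$, which is false for $J$ large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{scale}]
We shall fix universal constants $\gamma$, $W$ and $K\ge W$, in this order.

\emph{Step 1. Choice of a ball.} The pairs $(y,\rho)$ with $|y|\le2$, $\rho\le e^{-100}$ and $\E(y,\rho)\ge K$ form a compact set, because $\E(y,\rho)\to-\infty$ uniformly as $\rho\to0$. If this set is empty we are done. Otherwise, let $(x,e^{-J_0})$ maximize $(2-|y|)\log(1/\rho)$ on it, and put $d_0=2-|x|$. It suffices to prove that $J_0\le CL^p$, and we may assume that $d_0J_0\ge1$.

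Let $R=d_0/(2J_0)\ge1/(2J_0^2)$. For $y\in B_R(x)$ we have $(2-|y|)(J_0+1)>d_0J_0$, so that $\E(y,e^{-J_0-1})<K$ by maximality. We rescale $B_R(x)$ to $B_1$ and keep the name $u$. Then
\begin{equation}\label{picked}
u\ge-L'\ \text{ in }B_1,\qquad\E(0,e^{-J})\ge K,\qquad\E(y,e^{-J-1})<K\ \text{ for }y\in B_1,
\end{equation}
where $L'\le L+C\log J_0$ and $J_0/2\le J\le J_0$.

Let $\Phi$ and $\Psi$ be given by Lemma~\ref{lyap} at the origin, with $t_0=1-J$. Put $X(t)=1+(t-t_0)/K$.

\emph{Step 2. Two bounds.} If $\Phi(t_0)\le W$, then Lemma~\ref{lyap}(a) gives $\ell(0,4e^{-J})\le CW$. By \eqref{picked} and Lemma~\ref{start}, rescaled by $e^{-J}$, this is impossible when $K$ is large in terms of $W$. We choose $K$ in this way, so that
\begin{equation}\label{init}
\Psi(t_0)\ge\Phi(t_0)>W .
\end{equation}
Next we apply Lemma~\ref{up} with $r=2e^{t+4}$ and $\rho=e^{-J-5}$. At the times when \eqref{good} holds, it gives
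\begin{equation}\label{Eup}
\E(t+4)\le C\big(\Phi(t)+KX(t)\big),
\end{equation}
with $C$ independent of $\gamma,W,K$. At $t=-10$, by Lemma~\ref{basic}(c), it gives $\E(-6)\le CL'(L'+J+K)$. Hence
\begin{equation}\label{top}
\Psi(-10)\le CL'+C\log J .
\end{equation}

\emph{Step 3. Growth.} We claim that $\Psi\ge WX^\gamma$ on $[t_0,-10]$. By \eqref{init} and continuity, it is enough to check that
\begin{equation}\label{claim}
\Psi'\ge(WX^\gamma)'=\gamma\frac WKX^{\gamma-1}\qquad\text{a.e. on }\{\tfrac12WX^\gamma<\Psi<WX^\gamma\}.
\end{equation}
We shall take $\gamma\le1$, so this is clear where $\Psi'\ge1$. At the remaining times \eqref{good} and \eqref{Eup} hold, and then
\[
\Psi\le\Phi+C+C\log(\Phi+X)\le2\Phi+C\log X+C .
\]
If $W$ is large in terms of $\gamma$, it follows that $\Phi\ge WX^\gamma/8$, and that the numerator in \eqref{good} is at least $c\,\Phi/2$. Moreover $\Phi\le\Psi\le KX$. Using \eqref{Eup} once more,
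\[
\Psi'\ge c_2\frac WKX^{\gamma-1},
\]
where $c_2$ is independent of $\gamma,W,K$. The choice $\gamma=\min\{c_2,1\}$ proves \eqref{claim}.

Evaluating at $t=-10$ and using \eqref{top}, we get $J_0^\gamma\le C(L+\log J_0)$. Therefore $J_0\le CL^{1/\gamma}$.
\end{proof}

\section{Proofs of the main results}\label{s6}

\begin{proof}[Proof of Theorem~\ref{local}]
Take $\rho=\exp(-CL^p)$ as in Proposition~\ref{scale}. Lemma~\ref{up} with $x=0$ and $r=1$ gives the second estimate, because $\inf_{B_2}u\le C$. The same lemma with $x\in B_1$ and $r=\frac14$, together with Lemma~\ref{basic}(c), gives $E(x,\frac18)\le CL^{p+1}$. The first estimate follows by covering, after renaming $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The constants now depend on $\Omega$ and $\lambda_0$. We have $u>0$, and $\lambda$ is less than the first Dirichlet eigenvalue of $\Omega$. The notation $\mu,\Theta,\sigma$ refers to $u+\log\lambda$, which solves \eqref{eq}. For $x\in\Omega$ we write $d=d(x)$, and we set
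\[
a(x)=\inf_{B_{d/2}(x)}u,\qquad P=\int_{\partial\Omega}u_\nu^2 .
\]

\emph{Step 1. Estimates on the balls $B_{d/2}(x)$.} Since $u$ is positive and superharmonic, the weak Harnack inequality and the Green representation give
\begin{equation}\label{wh}
\fint_{B_{d/2}(x)}u+(\Theta+\sigma)(x,d/2)\le Ca(x).
\end{equation}
If $a(x)$ is small, Lemma~\ref{small} gives $\lambda e^u\le Cd^{-2}$ in $B_{d/8}(x)$. By \eqref{wh}, $u$ is then bounded in $B_{d/16}(x)$, and so is $\Delta u$. Thus there is $\eps_1>0$ such that
\begin{equation}\label{reg}
a(x)\le\eps_1\quad\Longrightarrow\quad u(x)\le C\big(a(x)+d^2\big).
\end{equation}

Let $d$ be small and $z\in\partial\Omega\cap B_{2d}(x)$. Consider the interior ball of radius $d$ tangent to $\partial\Omega$ at $z$. By a chain of weak Harnack inequalities, $u\ge c\,a(x)$ on the concentric ball of radius $d/2$. Hopf's barrier gives $|u_\nu(z)|\ge c\,a(x)/d$. Hence
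\begin{equation}\label{hopf}
a(x)^2\le C\int_\Gamma u_\nu^2\qquad\text{for every }\Gamma\subset\partial\Omega\cap B_{2d}(x)\text{ with }|\Gamma|\ge d^2 .
\end{equation}

Finally, we rescale $B_d(x)$ to $B_4$ and apply Theorem~\ref{local} with $L=C(1+|\log d|)$. This gives
\begin{equation}\label{whit}
\int_{B_{d/4}(x)}u\,d\mu\le C(1+|\log d|)^p\,\mu(B_{d/2}(x)).
\end{equation}

\emph{Step 2. The energy bound.} We have $\int_\Omega|\nabla u|^2=\int_\Omega u\,d\mu$. Fix a small $\delta>0$. By \eqref{whit} and Lemma~\ref{basic}(c), the region $\{d>\delta\}$ contributes at most $C_\delta$ to the last integral. By \eqref{reg}, the region $\{a\le\eps_1\}$ contributes at most $C$.

For $s=2^{-j}\delta$, $j\ge1$, take a maximal $\frac s4$-separated family $\{x_i\}$ in $\{s<d\le2s,\ a>\eps_1\}$. The sets $\partial\Omega\cap B_{2d(x_i)}(x_i)$ have bounded overlap, so \eqref{hopf} gives
\[
\sum_ia(x_i)\le\eps_1^{-1}\sum_ia(x_i)^2\le CP .
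\]
By \eqref{wh} and \eqref{whit}, this layer contributes at most $Cs|\log s|^pP$. Summing over $j$,
\begin{equation}\label{EP}
\int_\Omega|\nabla u|^2\le C_\delta+C\delta|\log\delta|^pP .
\end{equation}
For any smooth vector field $\mathbf X$, the Pohozaev identity yields
\begin{equation}\label{poh}
\int_{\partial\Omega}u_\nu^2\;\mathbf X\cdot\nu\le C\int_\Omega|D\mathbf X|\,\big(|\nabla u|^2+\lambda(e^u-1)\big).
\end{equation}
Taking $\mathbf X=\nu$ on $\partial\Omega$ and using $e^u-1\le ue^u$, we get $P\le C\int_\Omega|\nabla u|^2$. For $\delta$ small, \eqref{EP} then gives
\[
P+\int_\Omega\big(|\nabla u|^2+ue^u\big)\le C .
\]

\emph{Step 3. The bound near the boundary.} Fix $x_0\in\partial\Omega$. For small $r$ put
\[
P(r)=\int_{\partial\Omega\cap B_r(x_0)}u_\nu^2,\qquad\omega(r)=P(20r)-P(r/10).
\]
If $x\in\Omega$ and $r\le|x-x_0|\le4r$, the set $\Gamma=\partial\Omega\cap B_{2d}(x)\setminus B_{r/10}(x_0)$ has area at least $d^2$. Indeed, nothing is removed when $d\le r/4$, and otherwise the removed area is less than $d^2$. Hence $a(x)^2\le C\omega(r)$ by \eqref{hopf}.

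Suppose that $\omega(r)$ is smaller than a suitable constant. Then \eqref{reg} gives $u\le C(\sqrt{\omega(r)}+r^2)$ at all these points. By boundary gradient estimates,
\[
r|\nabla u|\le C\big(\sqrt{\omega(r)}+r^2\big)\qquad\text{in }\Omega\cap\{2r\le|x-x_0|\le3r\}.
\]
We use \eqref{poh} with $\mathbf X=\psi\,\nu(x_0)$, where $\psi$ is a cut-off between $B_{2r}(x_0)$ and $B_{3r}(x_0)$. The result is
\[
P(2r)\le C\big(\omega(r)+r^2\big).
\]
Now let $r_i=200^{-i}$ for $q<i\le2q$. Since $\sum_i\omega(r_i)\le P\le C$, one of these radii satisfies $\omega(r_i)\le C/q$. For $q$ large we conclude that $P(r_{2q})\le C/q$, uniformly in $x_0$.

By \eqref{hopf}, if $q$ is fixed large enough, then $a(x)\le\eps_1$ whenever $d(x)\le r_{2q}/3$. So $u$ is bounded in this strip by \eqref{reg}, and elliptic regularity gives the $C^2$ bound in a smaller strip. Finally, $-\Delta u\ge\lambda_0$ implies $|u_\nu|\ge c$ on $\partial\Omega$. Together with the $C^2$ bound, this gives $|\nabla u|\ge c/2$ near $\partial\Omega$.
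\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
By Theorem~\ref{main}, along a subsequence $\lambda_j\to\lambda$, and $u_j\to u$ weakly in $H^1_0(\Omega)$ and almost everywhere. The bound on $\int_\Omega u_je^{u_j}$ makes $e^{u_j}$ equi-integrable. Hence $e^{u_j}\to e^u$ in $L^1(\Omega)$, and consequently $\nabla u_j\to\nabla u$ in $L^1(\Omega)$.

Let $\Sigma$ be the set of points having no neighbourhood on which the sequence is bounded. It is a compact subset of $\Omega$ by Theorem~\ref{main}, and the convergence is smooth outside it. By Lemma~\ref{small}, $\Sigma$ contains no point $x$ at which
\[
\lim_{r\to0}\frac1r\int_{B_r(x)}\big(|\nabla u|^2+e^u\big)=0 .
\]
Since the integrand belongs to $L^1(\Omega)$, this condition holds at $\mathcal H^1$-almost every point.
\end{proof}

\end{document}
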